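\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\rat}{rat}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\iHom}{\mathcal{H}om}
\newcommand{\D}{\mathrm{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\A}{\mathcal{A}}
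\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\mathrm{D}}

\begin{document}

\title[The six operations for analytic mixed Hodge modules]{The six operations for mixed Hodge modules on complex analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the six operations for Saito's mixed Hodge modules on compact complex spaces, and more generally on complex spaces near a compact subset, with inverse images for all holomorphic maps and direct images for projective ones. In general they do not exist on the derived category of mixed Hodge modules, and we define them on a canonical enlargement with the same heart.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{germ} $X$ we mean the germ of a Hausdorff complex space along a compact subset $K$. A compact complex space, with any singularities, is an example. We write $\MHM(X)$ for Saito's category of graded-polarizable rational mixed Hodge modules defined near $K$, and $\D^b_c(X)$ for the category of bounded analytically constructible $\Q$-complexes defined near $K$.

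For algebraic varieties, Saito showed that the categories $\D^b\MHM$ carry the six operations \cite[\S4]{Sa90}. For analytic spaces he obtained only cohomological functors $\HH^kf^*$, $\HH^kf^!$ and, for projective $f$, $\HH^kf_*$. He leaves open whether the derived categories behave well there \cite[Remark 4.11(ii)]{Sa13}. On a general complex space one therefore lacks the constant Hodge complex, the tensor product of complexes and the adjunction morphisms. Arguments have had to be recast in cohomological terms, as in \cite{PS}, or confined to the algebraic case, as in \cite{De}.

The category $\D^b\MHM(X)$ is in fact too small (Example \ref{nocurves}). We show that it has an enlargement on which the whole formalism exists.

\begin{theorem}\label{main}
To every germ $X$ one can attach a triangulated category $\D(X)$, with a bounded $t$-structure whose heart is $\MHM(X)$, and a conservative functor $\rat:\D(X)\to\D^b_c(X)$ extending the underlying perverse sheaf, in such a way that the following hold.
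\begin{enumerate}
\item[(i)] The category $\D(X)$ is closed symmetric monoidal, with operations
$$\otimes:\D(X)\times\D(X)\to\D(X),\qquad \iHom:\D(X)^{\mathrm{op}}\times\D(X)\to\D(X)$$
and unit $\Q^H_X$. It has an object $\omega_X$ for which $\DD=\iHom(-,\omega_X)$ is an involution.
\item[(ii)] Every morphism $f:Y\to X$ induces functors
$$f^*:\D(X)\to\D(Y),\qquad f^!=\DD f^*\DD:\D(X)\to\D(Y),$$
pseudo-functorial in $f$, and $f^*$ is symmetric monoidal.
\item[(iii)] Every projective morphism $f:Y\to X$ induces a functor
$$f_*=f_!:\D(Y)\to\D(X),$$
right adjoint to $f^*$ and left adjoint to $f^!$. It commutes with $\DD$ and with arbitrary base change, and satisfies the projection and K\"unneth formulas. For a closed immersion it identifies $\D(Y)$ with the full subcategory of objects supported on $Y$.
\item[(iv)] All these operations commute with $\rat$. On $\MHM$ they induce Saito's duality, his external product, and his functors $\HH^kf^*$, $\HH^kf^!$, $\HH^kf_*$.
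\item[(v)] If $X$ is projective over a Stein germ, for instance a projective variety, then $\D(X)=\D^b\MHM(X)$.
\end{enumerate}
\end{theorem}

In the algebraic theory the operations are computed with resolutions built from affine open subsets, and a complex space may have no divisors at all. We look for the resolutions on larger spaces. An object of $\D(X)$ is a complex of mixed Hodge modules on the linear space $\V(\F)$ of some coherent sheaf $\F$ on $X$, with cohomology supported on the zero section. The central result is Proposition \ref{cover}: given a closed subspace $Z\subset X$, every module on $X$ becomes, on a suitable linear space, a quotient of a module whose restriction over $Z$ is perverse. Direct images are treated with the cone over a projective embedding. The constant complex of a singular space is glued from local ones.

For spaces projective over a Stein germ one expects Saito's algebraic arguments to carry over; the new case is that of spaces with few meromorphic functions. The use of acyclic objects and of the maximal extension to compare derived categories is due to Beilinson \cite{Be1,Be2}. The space on which we apply the maximal extension is MacPherson's graph construction \cite[Remark 5.1.1]{Fu}, a form of the deformation to the normal cone behind Verdier's specialization \cite{Ve}. Bernstein and Lunts \cite{BL} defined the equivariant derived category by means of auxiliary spaces; theirs map onto the given space, whereas ours contain it. For algebraic varieties, Ivorra and Morel \cite{IM} and Tubach \cite{Tu} develop ways of recovering the operations from exact functors on abelian categories. We define $f^!$ by duality and reduce base change to closed immersions, as Laszlo and Olsson do for Artin stacks \cite{LO}.

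\begin{remark}
Direct images are constructed for projective morphisms, which is the range of \cite[2.14]{Sa90}, and for complements of closed subspaces (\S\ref{opens}). We do not treat proper K\"ahler morphisms. Compactness of $K$ provides uniform bounds, in particular on the twist in Lemma \ref{amplex}. For a non-compact space the theorem applies near each compact subset.
\end{remark}

\subsection{Conventions}

A morphism of germs $(Y,K')\to(X,K)$ is a holomorphic map defined near $K'$ which sends $K'$ into $K$. It is a closed immersion (resp.\ projective) if it has a representative of this kind with $K'=f^{-1}(K)$. Projective means that $Y$ embeds over $X$ in $\PP(\E)$ for a coherent sheaf $\E$. A germ is \emph{Stein} if $K$ has a basis of Stein neighborhoods. Sheaves, modules and their morphisms are defined on unspecified neighborhoods of $K$. \emph{Locally} means on the germs $(X,x)$ for $x\in K$. A \emph{divisor} is the zero set of a section of a line bundle; it may contain irreducible components.

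The linear space $\V(\F)$ is the analytic spectrum of $\mathrm{Sym}\,\F$. Unless we say otherwise it is viewed as a germ along $K$, placed in the zero section. A surjection $\F\to\G$ gives a closed immersion $\V(\G)\to\V(\F)$.

Our triangulated categories and functors come from stable $\infty$-categories. To say that a functor \emph{commutes with $\rat$} is to give an isomorphism relating it to the functor of the same name on constructible complexes. For an adjoint functor we mean the comparison map obtained by adjunction. Since $\rat$ is conservative, a morphism which lifts an isomorphism of constructible complexes is an isomorphism.

A morphism $\rat M\to\rat N$ is called \emph{Hodge} if it comes from a morphism $M\to N$. In an abelian category on which $\rat$ is exact and faithful, this can be tested after composing with an epimorphism onto $M$ or a monomorphism out of $N$.

\section{Homological algebra}

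\subsection{Functors out of a derived category}\label{univ}

Let $\A$ be a small exact category and $\mathcal D$ a stable $\infty$-category. Restriction to $\A$ is an equivalence between exact functors $\D^b(\A)\to\mathcal D$ and additive functors $\A\to\mathcal D$ which send short exact sequences to fiber sequences \cite[\S7.4]{BCKW}.

Thus $\rat$ extends to derived categories, and so do its compatibilities with exact functors. Also, if $\A$ is abelian and two functors $\D^b(\A)\to\mathcal D$ are $t$-exact, then every isomorphism between the induced functors on hearts extends uniquely to the functors themselves.

\subsection{Acyclic resolutions}

\begin{lemma}\label{resolution}
Let $\A$ be an idempotent complete exact category, $\mathcal D$ a triangulated category with a $t$-structure, and $T:\D^b(\A)\to\mathcal D$ a triangulated functor with $T(\A)\subset\mathcal D^{\geq-n}$ for some $n\geq0$. Let $\mathcal P\subset\A$ consist of the objects $P$ with $TP\in\mathcal D^{\geq0}$. If every object of $\A$ is an admissible quotient of an object of $\mathcal P$, then $\D^b(\mathcal P)\to\D^b(\A)$ is an equivalence.
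\end{lemma}

\begin{proof}
The subcategory $\mathcal P$ is stable under extensions and under kernels of admissible epimorphisms. Hence the functor is fully faithful, by the dual of \cite[Theorem 12.1]{Ke}. If $TM\in\mathcal D^{\geq-m}$ with $m\geq1$, then $T$ sends the kernel of an admissible epimorphism $P\to M$, with $P\in\mathcal P$, into $\mathcal D^{\geq-m+1}$. So every object has a finite resolution by objects of $\mathcal P$, and the functor is essentially surjective.
\end{proof}

\section{Acyclic covers}

\subsection{Saito's functors}

We use the following results of \cite{Sa88,Sa90} on complex spaces. Unqualified numbers refer to \cite{Sa90}. Each functor and each morphism lifts its counterpart for perverse sheaves.

\begin{enumerate}
\item[(M1)] The category $\MHM(X)$ is abelian and $\rat$ is exact and faithful. Apart from the condition of polarizability, objects and morphisms are local on $X$. For a closed immersion $i:Z\to X$, the functor $i_*$ identifies $\MHM(Z)$ with the modules supported on $Z$ (2.17). Pure modules decompose by strict support. A pure module with strict support is polarizable if and only if its generic variation is, and the constant generic variation extends to such a module (3.21). Short exact sequences of polarizable pure modules of one weight split \cite[5.2.13]{Sa88}.

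\item[(M2)] There are an exact duality $\DD_0$ (2.6), an exact external product $\boxtimes$ (3.28), and exact functors $q^\dagger=q^*[d]$ for $q$ smooth of relative dimension $d$ (2.17). They commute with direct images by closed immersions. For a projection, $q^\dagger M=M\boxtimes\Q^H[d]$.

\item[(M3)] If $j:U\to X$ is the complement of a divisor, there are exact functors and morphisms $j_!j^*\to\mathrm{id}\to j_*j^*$, and
$$\Hom(j_!j^*M,N)=\Hom(M|_U,N|_U)=\Hom(M,j_*j^*N)$$
(2.8, 2.11, 2.17).

\item[(M4)] A holomorphic function $g$ has exact nearby and vanishing cycle functors, with unipotent parts $\psi_{g,1}$ and $\varphi_{g,1}$. For every $M$ there is an epimorphism $\xi_gM\to M$, bijective where $g\neq0$, such that the restriction of $\rat\xi_gM$ to $g=0$ is perverse (2.23). This is Beilinson's maximal extension.

\item[(M5)] A projective morphism $f$ has a cohomological functor $\HH^kf_*$ (2.14). It is compatible with closed immersions on either side, with external products, and with duality \cite[\S2.5]{Sa88}.

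\item[(M6)] Any morphism $f$ has cohomological functors $\HH^kf^*$ and $\HH^kf^!=\DD_0\HH^{-k}f^*\DD_0$ (2.19). They are defined locally, by factoring $f$ as a closed immersion followed by a projection, and we do not assume that they preserve global polarizability. If $i:Z\to X$ is defined by functions $g_a$, and $j_a$ is the complement of $g_a=0$, then $i_*\HH^ki^*M$ is the cohomology of the \v Cech complex
$$\check C(M)=\Big[\cdots\to\bigoplus_{a<b}j_{a!}j_a^*j_{b!}j_b^*M\to\bigoplus_aj_{a!}j_a^*M\to M\Big].$$
On a manifold, a module with locally constant cohomology is a shifted variation of mixed Hodge structure. On such modules inverse images, duals and external products are the usual ones.
\end{enumerate}

Let $q:\V(L)\to X$ be a line bundle and $h$ the complement of its zero section. For $M\in\MHM(X)$, placed on the zero section, there are exact sequences
\begin{equation}\label{seq1}
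0\to M\to h_!h^*q^\dagger M\to q^\dagger M\to0,
\end{equation}
\begin{equation}\label{seq2}
0\to q^\dagger M(1)\to h_*h^*q^\dagger M(1)\to M\to0.
\end{equation}
Indeed they exist for perverse sheaves, and locally they are the external products of $M$ with the corresponding sequences on $\C$.

We also use Artin vanishing in the form of \cite[10.3.17]{KS}. If $a$ is a Stein morphism and $P$ is perverse, then $Ra_*P\in\pD^{\leq0}$ and $Ra_!P\in\pD^{\geq0}$, provided these complexes are constructible.

\subsection{A criterion for polarizability}

\begin{lemma}\label{polar}
Let $W$ be a complex space and $k$ the complement of a divisor $H$. Let $N=k_*k^*N$ be a mixed Hodge module on $W$, not assumed globally polarizable. If $N|_{W\setminus H}$ is polarizable, then so is $N$.
\end{lemma}

\begin{proof}
The components of $\Gr^WN$ whose strict support is not contained in $H$ are polarizable by (M1). Let $P$ be a component supported in $H$. A polarization of a variation descends along a $\C^*$-bundle, because the fibers are connected. After pulling back to such a bundle we may therefore assume that $H$ is defined by a function $g$.

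Then $P=\varphi_{g,1}P$ is a pure subquotient of $\varphi_{g,1}N\simeq\psi_{g,1}N(-1)$, so it is enough to polarize $\Gr^W\psi_{g,1}N$. Kashiwara's canonical splitting of the relative monodromy filtration (\cite[3.2.9]{Ka}, \cite[1.5]{Sa90}) gives
$$\Gr^W_w\psi_{g,1}N\simeq\bigoplus_m\Gr^W_w\psi_{g,1}\Gr^W_mN.$$
Only the components of $\Gr^W_mN$ not supported in $H$ contribute to the right side. These are polarizable, so the graded pieces of their nearby cycles are polarizable by the definition of a polarization.
\end{proof}

\subsection{Existence of acyclic covers}

\begin{proposition}\label{cover}
Let $X$ be a germ, $\G$ a coherent sheaf, $L$ a line bundle, and $Z\subset X$ the zero set of a map $s:\G\to L$. Let $M\in\MHM(X)$. Then there are a module $\Xi\in\MHM(\V(\G\oplus L))$ and an epimorphism from $\Xi$ onto $M$, placed on the zero section, such that the restriction of $\rat\Xi$ to the preimage of $Z$ is perverse.
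\end{proposition}

\begin{proof}
Fix a representative of $X$ on which the data are defined. In this proof linear spaces are taken in full, and we pass to germs at the end.

\emph{Step 1: a construction on $V=\V(\G)$ when $L=\OO$.} View $s$ as a section of $V\to X$ and put
$$W=\{(v,[t_0:t_1])\in V\times\PP^1:\ t_0v=t_1s(x)\},\qquad t=t_1/t_0,$$
where $x$ is the image of $v$ in $X$. Let $\pi:W\to V$ and $w:W\to X\times\PP^1$ be the projections. The map $\pi$ is projective. It identifies the divisor $H=\{t=\infty\}$ with the preimage $V_Z$ of $Z$. The map $w$ identifies the complement $k:W\setminus H\to W$ with $X\times\C$, and there $\pi$ becomes the Stein morphism
$$a:X\times\C\to V,\qquad a(x,t)=ts(x).$$

Let $E\in\MHM(\PP^1)$ be the $*$-extension of $\Q^H_{\C^*}(1)[1]$, and set
$$N=k_*k^*\HH^0w^*(M\boxtimes E).$$
This module is polarizable by Lemma \ref{polar}. The residue at $t=0$ is an epimorphism from $N$ onto $M$, placed on $X\times\{0\}$.

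Put $u=1/t$, and glue $\xi_uN$ on $\{t\neq0\}$ to $N$ on $\{t\neq\infty\}$. We obtain a module $\widetilde N$ with an epimorphism $\widetilde N\to N$ whose kernel is supported on $H$. Each strict support component of $\Gr^W\widetilde N$ is either a component of $\Gr^WN$, or is supported in $H$ and is a component of $\Gr^W\xi_uN$. So $\widetilde N$ is polarizable, and we may define
$$\Xi(s,M)=\HH^0\pi_*\widetilde N.$$

The localization triangle for $H$ gives a triangle
\begin{equation}\label{triangle}
A(s,M)\to R\pi_*\rat\widetilde N\to B(s,M),
\end{equation}
where $A(s,M)=Ra_!\rat(M\boxtimes E|_\C)$ and $B(s,M)=(\rat\widetilde N)|_H$. By (M4), $B(s,M)$ is a perverse sheaf supported on $V_Z$.

We claim that $A(s,M)$ is perverse and vanishes on $V_Z$. Over $Z$ the map $a$ contracts the line $\C$, and $R\Gamma_c(\C,\rat E)=0$. This gives the vanishing. Over $X\setminus Z$ the map $a$ is a closed immersion. Hence $A(s,M)$ is the extension by zero of a perverse sheaf, and lies in $\pD^{\leq0}$. It lies in $\pD^{\geq0}$ by Artin vanishing, which proves the claim. Thus \eqref{triangle} is a short exact sequence of perverse sheaves with middle term $\rat\Xi(s,M)$.

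Next consider the epimorphisms $\widetilde N\to N\to M$. The kernel of the first is supported on $H$, where $\pi$ is a closed immersion. The kernel of the second has underlying sheaf $Rk_*P$ with $P$ perverse on $X\times\C$, and its direct image $Ra_*P$ lies in $\pD^{\leq0}$. So $\HH^1\pi_*$ vanishes on both kernels, and $\Xi(s,M)\to M$ is an epimorphism.

\emph{Step 2: the general case.} Let $q:\V(L)\to X$ be the projection and $\tau:q^*L\to\OO$ the tautological map. Apply Step 1 on $\V(L)$ to $s_1=\tau\circ q^*s$ and $M_1=q^\dagger M(1)$. Let $h$ denote the complement of the divisor $\tau=0$, and put
$$\Xi=h_*h^*\Xi(s_1,M_1).$$
Since $h_*h^*$ is exact, $\Xi$ surjects onto $h_*h^*M_1$, and hence onto $M$ by \eqref{seq2}. For the same reason $\rat\Xi$ is an extension of the perverse sheaf $Rh_*h^*B(s_1,M_1)$ by $Rh_*h^*A(s_1,M_1)$.

The former is supported over $Z$, because $s_1$ and $s$ have the same zeros where $\tau\neq0$. It remains to show that the latter vanishes over $Z$. This is local on $X$, so trivialize $L$. Then $A(s_1,M_1)$ is a direct image with proper support under $(x,\tau,t)\mapsto(\tau,t\tau s(x))$. The substitution $t'=t\tau$ identifies $h^*A(s_1,M_1)$ with $\Q_{\C^*}[1]\boxtimes A(s,M)$. Therefore
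$$Rh_*h^*A(s_1,M_1)\simeq Rh_*\Q_{\C^*}[1]\boxtimes A(s,M),$$
and this vanishes over $Z$ by Step 1.
\end{proof}

\section{The category $\D(X)$}

\subsection{Ample families}

Let $\Phi=(\F_\alpha)$ be a family of coherent sheaves on a germ $X$. The size of all index sets is bounded by a fixed, sufficiently large cardinal. For a finite set $J$ of indices put $\F_J=\bigoplus_{\alpha\in J}\F_\alpha$ and $X_J=\V(\F_J)$. These germs form a filtered system of closed immersions, and we set
$$\MHM(X_\Phi)=\varinjlim_J\MHM(X_J).$$
This abelian category contains $\MHM(X)$ as a Serre subcategory. Let
$$\D_\Phi(X)\subset\D^b\MHM(X_\Phi)$$
be the full subcategory of complexes with cohomology in $\MHM(X)$. It has a bounded $t$-structure with heart $\MHM(X)$. We call this $t$-structure perverse and write $\pH^k$ for its cohomology. The conservative functor $\rat:\D^b\MHM(X_\Phi)\to\varinjlim\D^b_c(X_J)$ sends $\D_\Phi(X)$ to $\D^b_c(X)$. For $f:Y\to X$ we abbreviate $Y_{f^*\Phi}$ to $Y_\Phi$.

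\begin{definition}
The family $\Phi$ \emph{generates} a coherent sheaf $\G$ if, for every finite set $J_0$ of indices, $\G$ is a quotient of $\F_J$ for some $J$ disjoint from $J_0$. It is \emph{complete} if it generates every coherent sheaf. It is \emph{ample} if for every coherent $\G$ there is a line bundle $L$ such that $\Phi$ generates $L$ and $\G\otimes L$.
\end{definition}

Complete families exist and are ample. The sheaves generated by $\Phi$ are stable under finite sums. An ample family restricts to an ample family on a closed subgerm.

\begin{lemma}\label{amplex}
If $f:Y\to X$ is projective and $\Phi$ is complete, then $f^*\Phi$ is ample.
\end{lemma}

\begin{proof}
Let $\G$ be coherent on $Y$ and $L=\OO_Y(m)$. For $m$ large, the maps $f^*f_*L\to L$ and $f^*f_*(\G\otimes L)\to\G\otimes L$ are surjective near $f^{-1}(K)$, by the theorem of Grauert and Remmert \cite[IV.2.1]{BS}.
\end{proof}

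\subsection{Closed immersions}

\begin{proposition}\label{closed}
Let $i:Z\to X$ be the zero set of a map $\G\to L$, where $L$ is a line bundle and $\Phi$ generates $\G$ and $L$. Then
$$i_*:\D^b\MHM(Z_\Phi)\to\D^b\MHM(X_\Phi)$$
is fully faithful, and its image consists of the complexes with cohomology supported over $Z$. It has a left adjoint $i^*$ and a right adjoint $i^!$, both commuting with $\rat$.

If $\Phi$ is ample, this applies to every closed subgerm.
\end{proposition}

\begin{proof}
Near $K$ the set $Z$ is locally defined by at most $n$ equations, for some $n$. Restriction of constructible complexes from $X_J$ to $Z_J$ then has perverse amplitude $[-n,0]$ for every $J$. Let $\mathcal P\subset\MHM(X_\Phi)$ consist of the modules whose restriction is perverse.

Let $M\in\MHM(X_{J_0})$. Proposition \ref{cover}, applied on $X_{J_0}$, gives a cover of $M$ on $X_{J_0}\times_X\V(\G\oplus L)$. This germ embeds in $X_{J_0\sqcup J}$ for some $J$. So every module is a quotient of an object of $\mathcal P$, and $\D^b(\mathcal P)=\D^b\MHM(X_\Phi)$ by Lemma \ref{resolution}.

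The module $\HH^0i^*M$ is the largest quotient of $M$ supported over $Z$; in particular it is polarizable. The functors $\HH^0i^*$ and $i_*$ between $\mathcal P$ and $\MHM(Z_\Phi)$ are exact and adjoint, with invertible counit. The same then holds on derived categories. For $P\in\mathcal P$ the unit $P\to i_*\HH^0i^*P$ lifts the topological unit, so the left adjoint commutes with $\rat$. The image of $i_*$ is the triangulated subcategory generated by $\MHM(Z_\Phi)$. The right adjoint is $\DD_0i^*\DD_0$.

For the last assertion use the map $\mathcal I\otimes L\to L$, where $\mathcal I$ is the ideal of $Z$.
\end{proof}

\begin{remark}\label{cech}
If $Z$ is defined by functions, then $i_*i^*M$ is the total complex of $\check C(M)$. Indeed $\check C(M)$ has cohomology supported over $Z$, and $i^*$ kills its terms other than $M$, as one sees after applying $\rat$.
\end{remark}

\subsection{Independence of the family}\label{indep}

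A \emph{morphism} of families $(\F_\alpha)\to(\F'_\beta)$ is an injection $\iota$ of index sets together with surjections $\F'_{\iota(\alpha)}\to\F_\alpha$. It induces closed immersions of linear spaces, so $\D_\Phi(X)$ is a covariant functor of $\Phi$.

\begin{proposition}\label{stable}
If $\Phi$ is ample, every morphism $\Phi\to\Phi'$ induces an equivalence $\D_\Phi(X)\to\D_{\Phi'}(X)$.
\end{proposition}

\begin{proof}
Suppose first that $\Phi'$ is obtained by adding one sheaf $\G$. Choose $L$ such that $\Phi$ generates $L$ and $\G\otimes L$. The zero section of $\V(\G)$ is the zero set of the tautological map $\G\otimes L\to L$. By Proposition \ref{closed}, applied on $\V(\G)$, the functor $\D^b\MHM(X_\Phi)\to\D^b\MHM(X_{\Phi'})$ is fully faithful. It therefore identifies the triangulated subcategories generated by $\MHM(X)$.

Direct sums and a filtered colimit now give the result for any inclusion $\Phi\to\Phi\sqcup\Psi$. In general $\Phi'$ is ample. For a further ample family $\Phi_0$, the categories $\D_{\Phi\sqcup\Phi_0}(X)$ and $\D_{\Phi'\sqcup\Phi_0}(X)$ are compatibly equivalent to $\D_{\Phi_0}(X)$. They are also equivalent to $\D_\Phi(X)$ and $\D_{\Phi'}(X)$ respectively, and the assertion follows.
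\end{proof}

\begin{definition}
We set $\D(X)=\operatorname{colim}_\Phi\D_\Phi(X)$, the colimit of $\infty$-categories over all families on $X$.
\end{definition}

\begin{corollary}
For $\Phi$ ample, $\D_\Phi(X)\to\D(X)$ is an equivalence.
\end{corollary}

\begin{proof}
For any family $\Psi$, the category of morphisms $\Psi\to\Theta$ with $\Theta$ ample is weakly contractible, because of the natural maps $\Theta\to\Theta\sqcup\Phi\leftarrow\Psi\sqcup\Phi$. Hence the ample families are cofinal. Taking $\Psi$ empty shows that they form a weakly contractible category, and on it all transition functors are equivalences.
\end{proof}

This provides the $t$-structure and the functor $\rat$ of Theorem \ref{main}. The following exact functors are natural in the families, so they pass to the categories $\D$ and commute with $\rat$:
\begin{itemize}
\item restriction to a smaller compact set, Tate twists, nearby and vanishing cycles, and $\DD_0$;
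\item $i_*:\MHM(Z_\Psi)\to\MHM(X_{i_*\Psi})$, for a closed immersion $i$;
\item $\boxtimes:\MHM(X_\Phi)\times\MHM(Y_\Psi)\to\MHM((X\times Y)_{\mathrm{pr}_1^*\Phi\sqcup\mathrm{pr}_2^*\Psi})$.
\end{itemize}
The morphism of families $i_*i^*\Phi\to\Phi$ shows that this $i_*$ is the restriction of the one in Proposition \ref{closed}. So $i_*$ identifies $\D(Z)$ with the objects of $\D(X)$ supported on $Z$, and it has adjoints $i^*$ and $i^!$.

The adjoints commute with restriction to smaller compact sets, and the natural map
$$(i\times i')^*(M\boxtimes M')\to i^*M\boxtimes i'^*M'$$
is invertible. Both statements are checked after applying $\rat$. For a module $M$, Remark \ref{cech} shows that the identification of the perverse sheaves underlying $\pH^ki^*M$ and $\HH^ki^*M$ is locally Hodge. Hence $\pH^ki^*M=\HH^ki^*M$.

\subsection{Computation of $\D(X)$ for $X$ projective over a Stein germ}

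\begin{proposition}\label{stein}
If $X$ is projective over a Stein germ, the functor $\D^b\MHM(X)\to\D(X)$ given by the empty family is an equivalence.
\end{proposition}

\begin{proof}
The family $\Phi=(\OO,\OO,\dots)$ is complete on a Stein germ by Cartan's Theorem A. It is thus ample on $X$ by Lemma \ref{amplex}. It suffices to show that the zero section induces a fully faithful functor
$$\D^b\MHM(X\times\C^n)\to\D^b\MHM(X\times\C^{n+1}).$$
The proof of Proposition \ref{closed} applies, with the covers $\xi_tM\to M$ for the last coordinate $t$.
\end{proof}

\begin{example}\label{nocurves}
Let $X$ be a compact connected smooth surface without curves, such as a very general complex torus of dimension two. A perverse sheaf on $X$ is locally constant outside a finite set, and the corresponding local system $P$ extends to $X$. The stalks and costalks of $P[2]$ lie in degrees $-2$ and $2$, so there are no nontrivial extensions between $P[2]$ and skyscraper sheaves. The largest subobject of a module with finite support therefore maps isomorphically to its largest quotient with finite support.

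Thus $\MHM(X)$ is the product of the category of variations and the category of modules with finite support. In $\D^b\MHM(X)$ there is then no nonzero map from $\Q^H_X$ to a complex supported at a point. So the inclusion of a point has no inverse image on $\D^b\MHM$ which is left adjoint to $i_*$ and commutes with $\rat$.
\end{example}

\subsection{Open complements}\label{opens}

Let $i:Z\to X$ be a closed subgerm with complement $U$, and let $j^*:\D(X)\to\D(U):=\D(X)/\D(Z)$ be the quotient functor. Since $i_*$ has both adjoints, so does $j^*$. We obtain a recollement \cite[1.4]{BBD}, with triangles
$$j_!j^*M\to M\to i_*i^*M,\qquad i_*i^!M\to M\to j_*j^*M$$
lifting the usual ones.

\begin{lemma}\label{openhom}
The category $\D(U)$ has a $t$-structure for which $j^*$ is $t$-exact. For $M,N\in\MHM(X)$, the morphisms $j^*M\to j^*N$ are the morphisms of mixed Hodge modules $M|_U\to N|_U$ defined near $K$.
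\end{lemma}

\begin{proof}
The functor $j_!j^*$ is right $t$-exact, because this holds after applying $\rat$. The first assertion follows, and so does the equality $\Hom(j^*M,j^*N)=\Hom(M',N)$ for $M'=\pH^0j_!j^*M$.

Morphisms $\rat M'\to\rat N$ correspond bijectively to morphisms of perverse sheaves on $U$. We must show that such a morphism is Hodge if it is Hodge on $U$. The question is local, so let $Z$ be defined by functions $g_a$. As $\rat M'$ has no quotient supported on $Z$, the map $\bigoplus_aj_{a!}j_a^*M'\to M'$ is an epimorphism. Its composite with the given morphism is Hodge by (M3).
\end{proof}

Let $d=\dim X$. We call $U$ \emph{generic} if $U_{\mathrm{red}}$ is smooth of pure dimension $d$ and $\dim Z<d$. Finitely many objects of $\D(X)$ always have locally constant cohomology on some generic $U$.

\begin{lemma}\label{sheaves}
The standard $t$-structure of $\D^b_c(X)$ induces a $t$-structure on $\D(X)$. If $F$ and $G$ lie in its heart, a morphism $\rat F\to\rat G$ which is locally Hodge is Hodge, and its lift is unique.
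\end{lemma}

\begin{proof}
We use induction on $d$. Fix a generic $U$, and consider the objects with locally constant cohomology on $U$. On their images in $\D(U)$, the standard $t$-structure is the perverse one shifted by $d$. Gluing it to the standard $t$-structure on $\D(Z)$ \cite[1.4.10]{BBD} proves the first assertion. Write $H^k$ for the standard cohomology. On the standard heart $\rat$ is exact and conservative, hence faithful, which gives uniqueness.

Let $u:\rat F\to\rat G$ be locally Hodge, and choose $U$ on which both sheaves are locally constant. The morphism $\pH^du$ is Hodge by (M1), so $u|_U$ lifts to $j^*F\to j^*G$. By induction $u|_Z$ is Hodge. Hence the composite of $u$ with the monomorphism $G\to H^0j_*j^*G\oplus i_*i^*G$ is Hodge, and so is $u$.
\end{proof}

\subsection{Gluing the constant complex}

\begin{definition}
A \emph{constant object} on $X$ is an object $C\in\D(X)$, together with an isomorphism $\rat C\simeq\Q_X$, with the following property. For every $x\in K$ and every closed immersion $e:(X,x)\to(\C^n,0)$, the resulting isomorphism $\rat C\simeq\rat e^*\Q^H_{\C^n}$ on $(X,x)$ is Hodge.
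\end{definition}

It is enough to check one embedding at each point. Indeed, the product of two embeddings factors through each of them by an embedding of manifolds, and along the latter $\Q^H$ restricts to $\Q^H$. It follows that constant objects exist locally, and that they are stable under $\boxtimes$ and under $i^*$ for closed immersions $i$. By Lemma \ref{sheaves}, between two constant objects there is exactly one isomorphism lifting the identity of $\Q_X$.

\begin{proposition}\label{constant}
Every germ $X$ has a constant object $\Q^H_X$.
\end{proposition}

\begin{proof}
Choose a generic $U$. By induction on the dimension, $\Q^H_Z$ exists. Let $I\in\MHM(X)$ be the pure module extending the constant variation on $U$, and put $G=H^0(j_*j^*I[-d])$. Then $\rat G=R^0j_*\Q_U$.

Let $C$ be a constant object on $(X,x)$. Lemma \ref{openhom} gives $j^*C\simeq j^*I[-d]$, and so the map $\Q_X\to\rat G$ lifts to $C\to G$ on $(X,x)$. Thus $\Q_Z\to\rat i^*G$ is locally Hodge. By Lemma \ref{sheaves} it lifts to $\Q^H_Z\to i^*G$. In the standard heart form the fiber product
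$$\Q^H_X=G\times_{i_*i^*G}i_*\Q^H_Z.$$
Its underlying sheaf is $\Q_X$. On $(X,x)$ it receives a morphism from $C$ lifting the identity, so it is a constant object.
\end{proof}

\section{The six operations}

\subsection{The functors $\otimes$ and $f^*$}

Let $\Delta$ be the diagonal of $X$, and let $\Gamma_f:Y\to Y\times X$ be the graph of a morphism $f:Y\to X$. Both are closed immersions of germs. We define
$$M\otimes M'=\Delta^*(M\boxtimes M'),\qquad f^*M=\Gamma_f^*(\Q^H_Y\boxtimes M).$$
These functors commute with $\rat$ and preserve constant objects.

\begin{lemma}\label{unit}
There is an isomorphism $M\otimes\Q^H_X\simeq M$, natural in $M\in\D(X)$, which lifts the usual one.
\end{lemma}

\begin{proof}
Let $\Phi$ be ample on $X$, and let $\Theta$ be an ample family on $X\times X$ containing $\mathrm{pr}_1^*\Phi\sqcup\mathrm{pr}_2^*\Phi$. By Proposition \ref{closed}, the formula $TM=\Delta^*(M\boxtimes\Q^H_X)$ defines a functor
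$$T:\D^b\MHM(X_\Phi)\to\D^b\MHM(X_{\Delta^*\Theta}).$$
The inclusion of $\Phi=\Delta^*\mathrm{pr}_1^*\Phi$ in $\Delta^*\Theta$ defines a second functor $T'$, which induces the identity of $\D(X)$. We have $\rat T\simeq\rat T'$, so $T$ is $t$-exact. By \S\ref{univ} it suffices to show that $\rat TM\simeq\rat T'M$ is Hodge for each module $M$ on $X_J$.

This is a local question. We may thus assume that $e:X\to(\C^n,0)$ is a closed immersion and $\Q^H_X=e^*\Q^H_{\C^n}$. All inverse images by closed immersions are now computed by \v Cech complexes (Remark \ref{cech}). So $TM$ is the restriction of $M\boxtimes\Q^H_{\C^n}$ to the graph of the composite $r:X_J\to X\to\C^n$.

Up to shift, $M\boxtimes\Q^H_{\C^n}$ is the smooth inverse image of $M$. It is therefore invariant under the automorphism $(y,z)\mapsto(y,z-r(y))$ of $X_J\times\C^n$, which carries the graph to $X_J\times\{0\}$. The restriction to the latter is $M\boxtimes0^*\Q^H_{\C^n}=M$.
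\end{proof}

For a closed immersion $f$ we have $\Gamma_f=(1\times f)\Delta$, so the lemma shows that $f^*$ is the functor defined earlier. It also gives $\mathrm{pr}_2^*M=\Q^H_{X'}\boxtimes M$ on a product $X'\times X$.

\begin{proposition}\label{monoidal}
The category $\D(X)$ is symmetric monoidal with unit $\Q^H_X$. The functors $f^*$ are symmetric monoidal and form a pseudo-functor. For a module $M$ one has $\pH^kf^*M=\HH^kf^*M$.
\end{proposition}

\begin{proof}
On modules, $\boxtimes$ and direct images by closed immersions have the usual isomorphisms of associativity, commutativity, transitivity and mutual compatibility. These are coherent because $\rat$ is faithful. They pass to the categories $\D$, and by adjunction to the functors $i^*$. Call their composites \emph{structural}.

The associativity and commutativity constraints of $\otimes$ are structural. We have $\Q^H_X\otimes\Q^H_X\simeq\Q^H_X$, and tensoring with $\Q^H_X$ is an equivalence by Lemma \ref{unit}. This makes $\Q^H_X$ a unit \cite[\S1]{DM}.

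For $f:Y\to X$ and $g:X\to S$ there are structural isomorphisms
$$f^*M\otimes f^*M'\simeq\Gamma_f^*\big((\Q^H_Y\otimes\Q^H_Y)\boxtimes(M\otimes M')\big),\qquad f^*g^*P\simeq\Gamma_{gf}^*(f^*\Q^H_X\boxtimes P).$$
On each right side the first factor is a constant object, so it is uniquely isomorphic to $\Q^H_Y$. This defines $f^*M\otimes f^*M'\simeq f^*(M\otimes M')$ and $f^*g^*\simeq(gf)^*$. In each coherence diagram, naturality lets us write both paths as the same structural isomorphism followed by an isomorphism of constant objects in the first factor. The latter is unique, so the diagram commutes. Since $\mathrm{id}^*$ is an equivalence, the isomorphism $\mathrm{id}^*\mathrm{id}^*\simeq\mathrm{id}^*$ yields a compatible isomorphism $\mathrm{id}^*\simeq\mathrm{id}$.

The last assertion is local. It follows from the cases of a closed immersion and of a projection.
\end{proof}

\subsection{The functor $\iHom$}

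\begin{proposition}\label{hom}
For $A\in\D(X)$ the functor $-\otimes A$ has a right adjoint $\iHom(A,-)$, which commutes with $\rat$.
\end{proposition}

\begin{proof}
Representable functors on a stable $\infty$-category are stable under fibers, and the comparison map with $R\iHom$ is natural in $A$. So the objects $A$ for which the statement holds form a triangulated subcategory. We argue by induction on $d=\dim X$. Using a generic $U$, it is enough to treat two cases.

If $A=i_*B$, then $C\otimes A\simeq i_*(i^*C\otimes B)$, and the right adjoint is $i_*\iHom(B,i^!-)$.

Suppose that $A=j_!P$, where $P=j^*N[-d]$ and $N$ is a module with locally constant cohomology on $U$. The subcategory $\D(Z)$ is a tensor ideal, so $\D(U)$ is symmetric monoidal and $C\otimes j_!P\simeq j_!(j^*C\otimes P)$. Put $P^\vee=j^*(\DD_0N)(-d)[-d]$. By (M6), the objects $P^\vee$ and $P\otimes P^\vee$ restrict on $U$ to the dual variation and to the tensor product of variations. Evaluation and coevaluation are morphisms of variations, so they lift to $\D(U)$ by Lemma \ref{openhom}. The triangle identities hold because they hold for local systems. Thus $P$ is dualizable, and the right adjoint is $j_*(P^\vee\otimes j^*-)$.

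In both cases the right adjoint is a composite of adjoints which commute with $\rat$.
\end{proof}

\subsection{Definition of $f_*$}

Let $f:Y\to X$ be projective and $\Phi$ a complete family on $X$. By Lemma \ref{amplex} we have $\D(Y)=\D_{f^*\Phi}(Y)$. We also write $f$ for the base changes $Y_J\to X_J$. Their direct images have perverse amplitude $[-n,n]$, where $n$ bounds the fiber dimension of $f$. Put $\A=\MHM(Y_\Phi)$ and
$$\A'=\{M\in\A:Rf_*\rat M\in\pD^{\leq0}\},\qquad\A''=\{M\in\A:Rf_*\rat M\text{ is perverse}\}.$$
These subcategories are stable under extensions and direct summands.

\begin{lemma}\label{cone}
The functors $\D^b(\A'')\to\D^b(\A')\to\D^b(\A)$ are equivalences.
\end{lemma}

\begin{proof}
By Lemma \ref{resolution} and its dual, it suffices to prove two statements. Every $M\in\A$ embeds in an object of $\A'$. Every $M\in\A'$ is a quotient of an object of $\A''$, with kernel in $\A'$.

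Embed $Y$ in $\PP(\E)$ and let $L=\OO_Y(1)$. The map $\pi:\V(L)\to\V(\E)$ is a closed immersion over the complement $h'$ of the zero section, and over the zero section it is $f$. If $M$ lives on $Y_{J_0}$, make the base change to $X_{J_0}$. As $\Phi$ generates $\E$, the map $\pi$ is then a restriction of $f:Y_J\to X_J$ for some $J\supset J_0$. So \eqref{seq1} and \eqref{seq2} are exact sequences in $\A$.

The direct images of their middle terms are $h'_!P$ and $Rh'_*P$, for a perverse sheaf $P$. The first lies in $\pD^{\leq0}$, which proves the first statement.

Now let $M\in\A'$. The direct image of $\rat q^\dagger M$ is perverse off the zero section, and its restriction to the zero section is $Rf_*\rat M[1]$. So $q^\dagger M\in\A'$, and the middle term of \eqref{seq2} lies in $\A'$ as well. Since $Rh'_*P\in\pD^{\geq0}$, it lies in $\A''$.
\end{proof}

The functor $\HH^0f_*:\A''\to\MHM(X_\Phi)$ is exact. By the lemma and \S\ref{univ}, it induces a functor $\D^b(\A)\to\D^b\MHM(X_\Phi)$ which commutes with $\rat$. In particular it respects the condition on supports, and we obtain
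$$f_*:\D(Y)\to\D(X).$$
Enlarging $\Phi$ or shrinking $K$ preserves $\A''$ and commutes with $\HH^0f_*$. So $f_*$ is independent of $\Phi$ and commutes with restriction to smaller compact sets. For a closed immersion it is the functor of \S\ref{indep}. If a module $M$ is represented by a bounded complex in $\A''$, the long exact sequences of (M5) give $\pH^kf_*M=\HH^kf_*M$.

\begin{lemma}\label{compat}
For closed immersions $i$, $i'$ and $P\in\D(X')$, there are isomorphisms
$$(if)_*\simeq i_*f_*,\quad(fi')_*\simeq f_*i'_*,\quad(1\times f)_*(P\boxtimes M)\simeq P\boxtimes f_*M,\quad f_*\DD_0\simeq\DD_0f_*$$
lifting the usual ones.
\end{lemma}

\begin{proof}
The condition defining $\A''$ is preserved by closed immersions, by external product with any module, and by duality. On $\A''$ the isomorphisms are those of (M5), and they extend to derived categories. For the third one, use a complete family on $X'\times X$ which contains the inverse images of the families on the two factors.
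\end{proof}

\section{Base change and duality}

\subsection{Base change and the projection formula}

\begin{proposition}\label{bc}
Let $f:Y\to X$ be projective and $g:X'\to X$ any morphism. Let $f':Y'\to X'$ and $g':Y'\to Y$ be the projections of the fiber product. There are natural isomorphisms
$$g^*f_*M\simeq f'_*g'^*M,\qquad f_*M\otimes N\simeq f_*(M\otimes f^*N)$$
lifting the usual ones.
\end{proposition}

\begin{proof}
Suppose that $g$ is a closed immersion. The map $f_*\to f_*g'_*g'^*\simeq g_*f'_*g'^*$ has an adjoint $g^*f_*\to f'_*g'^*$. It is invertible by topological proper base change.

In general, let $\gamma:Y'\to X'\times Y$ be the base change of $\Gamma_g$ by $1\times f$. Lemma \ref{compat} and the case just treated give
$$g^*f_*M\simeq\Gamma_g^*(1\times f)_*(\Q^H_{X'}\boxtimes M)\simeq f'_*\gamma^*\mathrm{pr}_2^*M\simeq f'_*g'^*M.$$
In the same way,
$$f_*M\otimes N\simeq\Delta^*(f\times1)_*(M\boxtimes N)\simeq f_*\Gamma_f^*(M\boxtimes N)\simeq f_*(M\otimes f^*N).\qedhere$$
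\end{proof}

\subsection{Adjunction}

\begin{theorem}\label{adjunction}
For $f$ projective, $f_*$ is right adjoint to $f^*$, and the unit and counit lift the usual ones.
\end{theorem}

\begin{proof}
We first lift the map $\Q_X\to Rf_*\Q_Y$. Its target lies in standard degrees $\geq0$, so we must show that $\Q_X\to\rat H^0f_*\Q^H_Y$ is Hodge. By Lemma \ref{sheaves} we may assume that $K$ is a point. Then $f$ factors as a closed immersion $i:Y\to\PP^m\times X$ followed by the projection $p$. Let $c:\PP^m\to\mathrm{pt}$ be the structure map. Since $H^0(\PP^m)=\Q(0)$, the required lift is
$$\Q^H_X\to c_*\Q^H_{\PP^m}\boxtimes\Q^H_X\simeq p_*\Q^H_{\PP^m\times X}\to p_*i_*\Q^H_Y\simeq f_*\Q^H_Y.$$

Now let $p_1,p_2$ be the projections of $Y\times_XY$ and $\delta$ its diagonal. Using Proposition \ref{bc}, define
\begin{gather*}
\eta:N\simeq\Q^H_X\otimes N\to f_*\Q^H_Y\otimes N\simeq f_*f^*N,\\
\varepsilon:f^*f_*M\simeq p_{2*}p_1^*M\to p_{2*}\delta_*\delta^*p_1^*M\simeq M.
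\end{gather*}
These natural transformations lift the topological unit and counit. The composites $\varepsilon f^*\circ f^*\eta$ and $f_*\varepsilon\circ\eta f_*$ therefore lift identities, and are invertible.

Hence the two maps between $\Hom(f^*N,M)$ and $\Hom(N,f_*M)$ defined by $\eta$ and $\varepsilon$ have bijective composites in both orders. So $\eta$ is the unit of an adjunction. Its counit lifts the topological one because $\eta$ does.
\end{proof}

\begin{corollary}\label{kunneth}
The functors $f_*$ form a pseudo-functor on projective morphisms, and
$$(f_1\times f_2)_*(M_1\boxtimes M_2)\simeq f_{1*}M_1\boxtimes f_{2*}M_2.$$
\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{monoidal} by adjunction. For the second, apply Lemma \ref{compat} to each factor in turn.
\end{proof}

\subsection{Biduality and the functor $f^!$}

Put $\omega_X=\DD_0\Q^H_X$ and $\DD=\iHom(-,\omega_X)$. The complex $\rat\omega_X$ is the dualizing complex of $X$, so $\DD$ lifts Verdier duality by Proposition \ref{hom}. The biduality map $M\to\DD\DD M$ is therefore an isomorphism. For any morphism $f$ we set $f^!=\DD f^*\DD$.

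\begin{proposition}\label{duality}
For $f$ projective, $f_*\DD\simeq\DD f_*$, and $f^!$ is right adjoint to $f_*$.
\end{proposition}

\begin{proof}
Apply $\DD_0$ to $\Q^H_X\to f_*\Q^H_Y$. By Lemma \ref{compat} the result is a morphism $f_*\omega_Y\to\omega_X$ lifting the trace. The composite
$$f_*\iHom(M,\omega_Y)\to\iHom(f_*M,f_*\omega_Y)\to\iHom(f_*M,\omega_X)$$
is invertible by Verdier duality. Consequently
$$\Hom(f_*M,N)=\Hom(\DD N,f_*\DD M)=\Hom(f^*\DD N,\DD M)=\Hom(M,f^!N).\qedhere$$
\end{proof}

\subsection{Computation of $\DD$ on modules}

\begin{proposition}\label{agree}
For $M\in\MHM(X)$, the identification $\rat\DD M\simeq\rat\DD_0M$ is Hodge.
\end{proposition}

\begin{proof}
Both functors are exact on $\MHM(X)$, so the modules with this property are stable under finite sums and subquotients. The question is local, and both functors commute with closed immersions. We take $K$ to be a point and use induction on $d=\dim X$. Choose a function $g$ such that $U=\{g\neq0\}$ is generic and $M$ has locally constant cohomology on $U$.

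Suppose first that $M=j_!j^*M$. This includes the case $d=0$. Both duals are then of the form $j_*(-)$. By the proof of Proposition \ref{hom}, both restrict on $U$ to the dual variation, with the same twist and shift. Lemma \ref{openhom} gives the assertion.

For the general case we use Beilinson's argument (\cite{Be2}; compare \cite[4.5]{Sa13}). We may assume that $g$ vanishes on $K$. Let $\Lambda\supset\Q^H$ be the unipotent Kummer variation of rank $b$ on $\C^*$, and put
$$N=j^*M\otimes g^*\Lambda,\qquad N'=j^*M\otimes g^*(\Lambda/\Q^H),\qquad R=\ker(j_!N\to j_*N').$$
The module $R$ contains $j_!j^*M$. For $b$ large it surjects onto $j_*j^*M$, a statement about perverse sheaves proved in \cite{Be2}. So $M'=M\times_{j_*j^*M}R$ surjects onto $M$ and embeds in $j_!N\oplus(M'/j_!j^*M)$. The first summand was treated above. The second is supported on $g=0$, and the induction hypothesis applies to it.
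\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The category, its $t$-structure and $\rat$ were constructed in \S\ref{indep}. Parts (i) and (ii) follow from Propositions \ref{monoidal} and \ref{hom} and from biduality. Part (iii) combines \ref{closed}, \ref{bc}, \ref{adjunction}, \ref{kunneth} and \ref{duality}. The compatibilities in (iv) were proved along with the constructions, except those of $\DD$ and $f^!$ with Saito's functors, which follow from Proposition \ref{agree}. Part (v) is Proposition \ref{stein}.
\end{proof}

\subsection{Pure complexes}

Call $C\in\D(X)$ \emph{pure of weight $w$} if $\pH^kC$ is pure of weight $w+k$ for all $k$. The formal argument of \cite[4.5]{Sa90} applies to $\D(X)$.

\begin{corollary}
A pure complex is the direct sum of its shifted cohomology modules. In particular, for $f:Y\to X$ projective and $M$ a pure module,
$$f_*M\simeq\bigoplus_k\HH^kf_*M[-k]\quad\text{in }\D(X).$$
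\end{corollary}

\begin{proof}
The complex $f_*M$ is pure by \cite[5.3.1]{Sa88}. It suffices to show that $\Ext^n(P,P')=0$ in $\MHM(X_\Phi)$ whenever $P$ has weights $\leq m$, $P'$ has weights $\geq m'$, and $n>m-m'$. This is clear for $n=0$.

For $n>0$, a given class comes from $\Ext^{n-1}(P_1,P')$ for some exact sequence $0\to P_1\to P_0\to P\to0$. We may replace $P_0$ by any subobject which still surjects onto $P$. Take first $W_mP_0$, and then the preimage of a splitting of $\Gr^W_mP_0\to\Gr^W_mP$. Now $P_1$ has weights $\leq m-1$, and we conclude by induction on $n$.
\end{proof}

\begin{thebibliography}{BCKW}

\bibitem[BS]{BS} C. B\u anic\u a and O. St\u an\u a\c sil\u a, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.

\bibitem[Be1]{Be1} A. Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

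\bibitem[Be2]{Be2} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289, Springer, 1987, 42--51.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BL]{BL} J. Bernstein and V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[BCKW]{BCKW} U. Bunke, D.-C. Cisinski, D. Kasprowski and C. Winges, \emph{Controlled objects in left-exact $\infty$-categories and the Novikov conjecture}, arXiv:1911.02338.

\bibitem[DM]{DM} P. Deligne and J. Milne, \emph{Tannakian categories}, Lecture Notes in Math. 900, Springer, 1982, 101--228.

\bibitem[De]{De} P. Descombes, \emph{Hyperbolic localization of the Donaldson--Thomas sheaf}, arXiv:2201.12215.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[IM]{IM} F. Ivorra and S. Morel, \emph{The four operations on perverse motives}, J. Eur. Math. Soc. 26 (2024).

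\bibitem[Ka]{Ka} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}, Publ. RIMS 22 (1986), 991--1024.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ke]{Ke} B. Keller, \emph{Derived categories and their uses}, Handbook of algebra, vol.~1, North-Holland, 1996, 671--701.

\bibitem[LO]{LO} Y. Laszlo and M. Olsson, \emph{The six operations for sheaves on Artin stacks I: Finite coefficients}, Publ. Math. IH\'ES 107 (2008), 109--168.

\bibitem[PS]{PS} C. Peters and M. Saito, \emph{Lowest weights in cohomology of variations of Hodge structure (II)}, arXiv:0812.2132.

\bibitem[Sa88]{Sa88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988), 849--995.

\bibitem[Sa90]{Sa90} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

\bibitem[Sa13]{Sa13} M. Saito, \emph{On the definition of mixed Hodge modules}, arXiv:1307.2140.

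\bibitem[Tu]{Tu} S. Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983), 332--364.

\end{thebibliography}

\end{document}
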